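\documentclass[a4paper,USenglish,cleveref,autoref]{lipics-v2021}
\nolinenumbers
\hideLIPIcs
\usepackage{amsmath,amssymb,tcolorbox,xspace}

\title{Layered Crossing Minimization and Linear Arrangement within $O(\sqrt{\log n})$}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\keywords{Graph drawing, two-sided crossing minimization, minimum linear arrangement, tournaments, QuickSort}
\ccsdesc[300]{Theory of computation~Approximation algorithms analysis}

\newcommand{\defproblem}[3]{\begin{tcolorbox}
\begin{tabular}{@{}l@{~~}p{0.84\textwidth}@{}}
\textsf{\textbf{Problem:}} & #1\\
\textsf{\textbf{Input:}} & #2\\
\textsf{\textbf{Task:}} & #3
\end{tabular}\end{tcolorbox}}
\newcommand{\TSCM}{\textsc{Two-Sided Crossing Minimization}\xspace}
\newcommand{\BCM}{\textsc{Balanced Crossing Minimization}\xspace}
\newcommand{\MLA}{\textsc{Minimum Linear Arrangement}\xspace}
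\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\qs}{qs}
\DeclareMathOperator{\net}{net}
\DeclareMathOperator{\pass}{pass}
\DeclareMathOperator{\del}{del}
\DeclareMathOperator{\front}{front}

\begin{document}
\maketitle

\begin{abstract}
In a layered drawing of a graph, the vertices lie on parallel lines, and the task is to order each line such that few edges cross. If there are two lines and one of the two orders is prescribed, constant-factor approximations are known. If both orders are free, polylogarithmic guarantees have been known only for restricted classes of graphs, through a connection with the minimum linear arrangement problem. For the latter problem, the best known ratio has been $O(\sqrt{\log n}\log\log n)$ since the work of Charikar, Hajiaghayi, Karloff, and Rao [SODA 2006] and of Feige and Lee [IPL 2007].

We give $O(\sqrt{\log n})$-approximation algorithms for two-sided crossing minimization on all bipartite graphs and for minimum linear arrangement. We obtain the same ratio for any number of layers if every inner vertex has equally many edges to its two neighboring layers, even under precedence and consecutiveness constraints. This covers tanglegrams of arbitrary trees, storylines with a fixed set of characters, and Sankey diagrams. All our algorithms replace linear orders by arbitrary tournaments. We prove that this relaxation is exact for linear arrangement and loses only a constant factor for these crossing problems. For many layers, the key fact is that reversing one arc of any tournament changes the output of QuickSort by $O(1)$ inversions in expectation.
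\end{abstract}

\section{Introduction}

A standard way to draw a hierarchical network is to distribute its vertices over parallel lines, called \emph{layers}, such that every edge joins two consecutive layers. The vertices of each layer are then permuted in order to reduce the number of crossings. This is the central step of the framework of Sugiyama, Tagawa, and Toda~\cite{STT}. It is NP-hard already for two layers, both in the \emph{two-sided} case, where both orders are free~\cite{GJ}, and in the \emph{one-sided} case, where one order is part of the input~\cite{EW}.

The one-sided case can be approximated well. The median heuristic of Eades and Wormald~\cite{EW} has ratio~$3$, and an algorithm of Nagamochi~\cite{Nag} has ratio $1.4664$. Recently, Giannopoulos et al.~\cite{OSLCM} showed that a variant of the median heuristic has ratio~$3$ also for the maximum number of crossings per edge. In practice, one-sided algorithms are applied to one layer after the other. Their guarantees, however, are relative to the order that is currently fixed, and they do not bound the quality of the final drawing.

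Much less is known once two layers are free. Shahrokhi, S\'ykora, Sz\'ekely, and Vrt'o~\cite{SSSV} obtained ratios $O(\log n)$ and $O(\log^2 n)$ under assumptions on the degrees and the density of the graph. To our knowledge, no polylogarithmic ratio has been known for all bipartite graphs; Fomin, Golovach, Inamdar, Saurabh, and Zehavi~\cite{FGISZ} describe even a nontrivial guarantee as an open challenge. Part of the difficulty is that edges with a common endpoint never cross. The optimum can therefore be tiny compared to the additive errors, such as the sum of the squared degrees, that arise in the usual estimates.

Shahrokhi et al.\ relate crossings to \MLA, the problem of placing the vertices of a graph at distinct integers such that the total edge length is minimum. This problem has been a testing ground for approximation techniques. Spreading metrics led to the ratios $O(\log n\log\log n)$~\cite{ENRS} and $O(\log n)$~\cite{RR}. After Arora, Rao, and Vazirani~\cite{ARV} had achieved $O(\sqrt{\log n})$ for sparsest cut, Charikar, Hajiaghayi, Karloff, and Rao~\cite{CHKR} and, independently, Feige and Lee~\cite{FL} obtained $O(\sqrt{\log n}\log\log n)$ for \MLA. This bound has stood for twenty years; see~\cite{Bonnet} for a recent account.

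\subparagraph{Our contribution.}
We study what happens if the relation ``is left of'' need not be transitive, that is, if linear orders are replaced by tournaments. Our problems then turn into instances of \textsc{Min 2CNF Deletion}, for which Agarwal, Charikar, Makarychev, and Makarychev~\cite{ACMM} gave an $O(\sqrt{\log n})$-approximation. This is the only external result that our algorithms need. Our work consists in showing that transitivity can be restored at little or no cost.

We first prove that, for \MLA, it can be restored at no cost at all; see \cref{sec:mla}. The proof is a short uncrossing argument. It yields an $O(\sqrt{\log n})$-approximation, and it also removes the factor $\log\log n$ from the ratios in~\cite{CHKR} for \textsc{Minimum Containing Interval Graph} and \textsc{Minimum Storage-Time Product}.

Next, we show that two tournaments with $c$ crossings can be turned into a 2-layer drawing with at most $10c$ crossings; see \cref{sec:two}. Hence \TSCM admits an $O(\sqrt{\log n})$-approximation on all bipartite graphs.

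With more layers, each order has to suit two neighboring layers at once. To handle this, we prove that QuickSort is stable: if it is run on two tournaments with the same random priorities, then the expected distance between the outputs is at most a constant times the distance between the inputs; see \cref{sec:stable}. In \cref{sec:many}, we deduce an $O(\sqrt{\log n})$-approximation for any number of layers, provided that the edges form a flow from the first layer to the last. The algorithm supports edge weights as well as precedence and consecutiveness constraints.

Finally, we observe that a ratio of $o(\sqrt{\log n})$ for two layers would carry over to \MLA, and that our relaxation fails without the flow condition; see \cref{sec:lower}.

\subparagraph{Further related work.}
Exact solvers treat layered crossing minimization as a cut problem with additional transitivity constraints~\cite{BWZ,GJLM}. These constraints are redundant for deciding whether there is a drawing without crossings~\cite{Rand,BRS}, and our results are quantitative versions of this fact. They are also redundant for tanglegrams of binary trees~\cite{BHTW}, where the ratio $O(\sqrt{\log n})$ therefore follows directly from~\cite{ACMM}.

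QuickSort on tournaments was analyzed by Ailon, Charikar, and Newman~\cite{ACN} for the feedback arc set problem, and van Zuylen and Williamson~\cite{vZW} showed how to choose pivots deterministically. Ailon and Mohri~\cite{AM} proved the special case of our stability theorem in which one of the two tournaments is transitive, with constant~$2$. Their identity for bipartite rankings also contains \cref{eq:position} below. A stability result of a similar flavor is known for random greedy independent sets~\cite{CHK}.

\section{Preliminaries}
\label{sec:prelim}

We use $n$ for the size of the instance. For simple graphs, our ratios remain the same if $n$ is read as the number of vertices. Weights are positive integers given in unary, and we model edge weights by parallel edges. Our approximation algorithms are randomized, run in polynomial time, and attain their ratio with high probability.

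A \emph{tournament} $T$ on a set $V$ contains, for any two distinct $u,v\in V$, exactly one of the arcs $u\to v$ and $v\to u$. We write $N_T^-(v)=\{u: u\to v\}$ and $N_T^+(v)=\{u: v\to u\}$, and $T[U]$ for the subtournament induced by $U$. We abbreviate $U\cup\{z\}$ to $U+z$. A linear order is a tournament without directed triangles, where $u\to v$ means that $u$ comes before~$v$. For tournaments $A$ and $B$ on the same set, $K(A,B)$ is the number of pairs that they orient differently. For tournaments $T$ and $T'$ on disjoint sets, the \emph{concatenation} $T\cdot T'$ is their union together with all arcs from $T$ to~$T'$.

An \emph{$h$-layer network} is a multigraph whose vertex set is partitioned into layers $V_1,\dots,V_h$ such that each edge joins consecutive layers. A \emph{relaxed drawing} consists of a tournament $T_i$ on each layer $V_i$. It is a \emph{drawing} if every $T_i$ is a linear order. Two edges $(x,y)$ and $(x',y')$ in $V_i\times V_{i+1}$ \emph{cross} if $x\to x'$ and $y'\to y$, or if $x'\to x$ and $y\to y'$. In particular, edges with a common endpoint do not cross.

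\defproblem{\TSCM}{A simple 2-layer network $G=(X,Y,E)$.}{Find a drawing of $G$ with the minimum number of crossings.}

A tournament satisfies the \emph{precedence constraint} $a\prec b$ if $a\to b$ and there is no $z$ with $b\to z\to a$. It satisfies the \emph{block constraint} $S\subseteq V$ if no vertex outside $S$ has both an in-neighbor and an out-neighbor in $S$. For a linear order, these conditions say that $a$ precedes $b$ and that $S$ is consecutive, respectively.

\subparagraph{Solving the relaxation.}
We use the following result on \textsc{Min 2CNF Deletion}.

\begin{theorem}[Agarwal et al.~\cite{ACMM}]
\label{thm:acmm}
Given a list of $N$ clauses with at most two literals each, one can find in randomized polynomial time an assignment whose number of violated clauses is at most $O(\sqrt{\log N})$ times the minimum.
\end{theorem}

We may declare some of the clauses \emph{hard}, provided that they can be satisfied simultaneously. Indeed, if we repeat each of them $N^2$ times, then the optimum is still at most $N$, so for large $N$ the algorithm violates none of them.

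A tournament is described by one Boolean variable per unordered pair. Then $[u\to v]$ is a literal, and its negation is $[v\to u]$. Precedence and block constraints are conjunctions of clauses with at most two literals, which we declare hard. An equivalence of two literals is expressed by two clauses, exactly one of which is violated if the equivalence fails. Two edges $(x,y)$ and $(x',y')$ without a common endpoint cross if and only if $[x\to x']\Leftrightarrow[y\to y']$ fails. Since every drawing is a relaxed drawing, we obtain the following.

\begin{observation}
\label{obs:relax}
Suppose that a layered network has a drawing with $k$ crossings that satisfies given precedence and block constraints. Then we can find, in randomized polynomial time, a relaxed drawing with $O(k\sqrt{\log n})$ crossings that satisfies these constraints.
\end{observation}

\subparagraph{Pivots.}
\emph{Pivoting} a tournament $T$ at a vertex $p$ yields the tournament
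\[
 T^p=T[N_T^-(p)]\cdot p\cdot T[N_T^+(p)].
\]
Equivalently, we reverse every arc whose two endpoints form a directed triangle with~$p$.

\begin{lemma}
\label{lem:pivot}
Every directed triangle of $T^p$ is a directed triangle of $T$ and avoids $p$. Every precedence or block constraint that is satisfied by $T$ is satisfied by $T^p$.
\end{lemma}
\begin{proof}
A directed triangle of a concatenation lies within one part, which gives the first claim. The constraint $a\prec b$ says that $a\to b$ is an arc that lies in no directed triangle. Such an arc is not reversed, and no directed triangles are created.

Now consider a block $S$ and a vertex $z\notin S$. If $p\notin S$, then $S$ lies within one of the three parts of $T^p$. The arcs between $z$ and $S$ are unchanged if $z$ lies in the same part, and they all have the same direction otherwise. If $p\in S$, then $z$ forms no directed triangle with $p$ and another vertex of $S$, so the arcs between $z$ and $S$ are unchanged.
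\end{proof}

Thus, once we have pivoted at $p$, further pivots do not change the arcs at $p$, and pivoting at $p$ again has no effect. Given distinct \emph{times} $t(v)$ for $v\in V$, let $\qs(T)$ be the linear order that we obtain by pivoting at all vertices in order of increasing time. A pivot in a concatenation affects only its own part, so $\qs(T\cdot T')=\qs(T)\cdot\qs(T')$. In particular, if $p$ is the earliest vertex, then $\qs(T)=\qs(T[N_T^-(p)])\cdot p\cdot\qs(T[N_T^+(p)])$. In other words, $\qs(T)$ is the output of QuickSort. Unless stated otherwise, the times are independent and exponentially distributed with mean~$1$.

\section{Algorithm for Linear Arrangement}
\label{sec:mla}

In this section, we consider the following problem.

\defproblem{\MLA}{A loopless multigraph $H=(V,E)$.}{Find a bijection $\pi\colon V\to\{1,\dots,|V|\}$ that minimizes $\sum_{ab\in E}|\pi(a)-\pi(b)|$.}

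\begin{theorem}
\label{thm:mla}
\MLA admits an $O(\sqrt{\log n})$-approximation.
\end{theorem}

We first extend the objective to tournaments. An edge $ab$ \emph{passes} a vertex $z\notin\{a,b\}$ in $T$ if exactly one of $a$ and $b$ lies in $N_T^-(z)$. Let $\pass_T(z)$ be the number of edges of $H$ that pass $z$. For positive vertex weights $w$, the \emph{net cost} of $T$ is
\[
 \net(T)=\sum_{z\in V}w(z)\pass_T(z).
\]
For unit weights and a linear order $\pi$, the total edge length is $|E|+\net(\pi)$. Other weights will be needed in \cref{sec:two}.

Recall that $f\colon 2^V\to\mathbb R$ is \emph{submodular} if $f(U\cap W)+f(U\cup W)\le f(U)+f(W)$ for all $U,W\subseteq V$. For a fixed tournament $T$, we measure the effect of a pivot $p$ on a vertex $z$ by
\[
 \Delta_f(p,z)=f\big(N^-_{T^p}(z)\big)-f\big(N^-_T(z)\big).
\]

\begin{lemma}
\label{lem:exchange}
If $f$ is submodular, then $\Delta_f(u,v)+\Delta_f(v,u)\le 0$ for all $u,v\in V$.
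\end{lemma}
\begin{proof}
For $u=v$, both terms are zero. Otherwise, we may assume that $u\to v$. In $T^v$, the vertex $u$ lies in the first part, so
\[
 N^-_{T^v}(u)=N_T^-(u)\cap N_T^-(v).
\]
In $T^u$, the vertex $v$ lies in the last part. Since $u\in N_T^-(v)$, we get
\[
 N^-_{T^u}(v)=N_T^-(u)\cup\{u\}\cup\big(N_T^+(u)\cap N_T^-(v)\big)=N_T^-(u)\cup N_T^-(v).
\]
Hence the claim is the submodular inequality for $N_T^-(u)$ and $N_T^-(v)$.
\end{proof}

\begin{lemma}
\label{lem:round}
Given $H$, $w$, and a tournament $T$ on $V$, we can find in deterministic polynomial time a sequence of pivots that turns $T$ into a linear order $\pi$ with $\net(\pi)\le\net(T)$.
\end{lemma}
\begin{proof}
We claim that every tournament $T$ satisfies
\begin{equation}
\label{eq:average}
 \sum_{p\in V}w(p)\big(\net(T^p)-\net(T)\big)\le 0.
\end{equation}
Fix an edge $ab$. Let $f(U)=1$ if $U$ contains exactly one of $a$ and $b$, and let $f(U)=0$ otherwise. This is a cut function and hence submodular. The contribution of $ab$ to the left-hand side of \cref{eq:average} is
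\[
 \sum_{p\notin\{a,b\}}\ \sum_{z\notin\{a,b\}}w(p)w(z)\Delta_f(p,z)
 \;+\sum_{p\in\{a,b\}}\ \sum_{z\notin\{a,b\}}w(p)w(z)\Delta_f(p,z).
\]
The first double sum is at most $0$ by \cref{lem:exchange}. For the second, note that a pivot at $a$ or $b$ changes an arc between $z$ and $\{a,b\}$ only if $a$, $b$, and $z$ form a directed triangle. In that case, $ab$ already passes $z$ in $T$. So each term of the second double sum is at most $0$, and \cref{eq:average} follows.

Vertices that lie in no directed triangle contribute $0$ to \cref{eq:average}. Hence, if $T$ is not a linear order, then some vertex $p$ of a directed triangle satisfies $\net(T^p)\le\net(T)$. We find such a vertex by trying all of them, replace $T$ by $T^p$, and repeat. By \cref{lem:pivot}, no vertex is chosen twice.
\end{proof}

\begin{proof}[Proof of \cref{thm:mla}]
For each edge $ab$ and each vertex $z\notin\{a,b\}$, take $w(z)$ copies of the equivalence $[a\to z]\Leftrightarrow[b\to z]$. A tournament $T$ violates exactly $\net(T)$ of these. By \cref{thm:acmm}, we find a tournament whose net cost is at most $O(\sqrt{\log n})$ times that of the best tournament, and hence of the best linear order. \Cref{lem:round} turns it into a linear order that is at least as good. For unit weights, adding $|E|$ to both costs can only improve the ratio.
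\end{proof}

The same argument shows that tournaments are an exact relaxation for every submodular linear ordering problem; see~\cite{ITT} for this class of problems.

\begin{proposition}
\label{prop:submodular}
Let $f$ be submodular, and let $\Phi_f(T)=\sum_{z\in V}f(N_T^-(z))$. Then $\Ex\,\Phi_f(\qs(T))\le\Phi_f(T)$ for every tournament $T$. Moreover, a linear order $\pi$ with $\Phi_f(\pi)\le\Phi_f(T)$ can be found with polynomially many evaluations of $f$.
\end{proposition}
\begin{proof}
By \cref{lem:exchange}, every tournament $T$ satisfies $\sum_p(\Phi_f(T^p)-\Phi_f(T))=\sum_{p,z}\Delta_f(p,z)\le 0$. Vertices that have already been pivots contribute $0$ to this sum. In the computation of $\qs(T)$, the next pivot is uniformly distributed among the other vertices, so no step increases $\Phi_f$ in expectation. For the second claim, we choose the best of these vertices in each step.
\end{proof}

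Fix $v\in V$, and let $f(U)=|U\cap\{v\}|$. Both $f$ and $-f$ are submodular, and $\Phi_f(T)=|N_T^+(v)|$. Thus QuickSort preserves out-degrees, and hence in-degrees, in expectation:
\begin{equation}
\label{eq:position}
 \Ex\,|N^-_{\qs(T)}(v)|=|N_T^-(v)|.
\end{equation}

We also obtain the following. Statements marked with $\star$ are proved in the appendix, where we also recall the definitions of the two problems.

\begin{corollary}[$\star$]
\label{cor:others}
\textsc{Minimum Storage-Time Product} and \textsc{Minimum Containing Interval Graph} admit $O(\sqrt{\log n})$-approximations.
\end{corollary}

\section{Algorithm for Two Layers}
\label{sec:two}

The net cost does not charge an edge for its own endpoints. This allows us to compare it with the number of crossings without any additive error.

\begin{theorem}
\label{thm:two}
Given a relaxed drawing of a simple 2-layer network with $c$ crossings, we can compute in deterministic polynomial time a drawing with at most $10c$ crossings. Consequently, \TSCM admits an $O(\sqrt{\log n})$-approximation.
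\end{theorem}

Let $G=(X,Y,E)$ be the given network. Components with at most two vertices can be drawn next to the rest without crossings, so we assume that there are none. Let $H$ be the subgraph of $G$ induced by the vertices of degree at least~$2$. Every other vertex is a leaf whose neighbor lies in $H$. In this section, degrees refer to $G$, whereas $\pass$ and $\net$ refer to $H$ with the weights $w(v)=\deg(v)$.

\begin{lemma}
\label{lem:todrawing}
From a linear order $\pi$ of $V(H)$, we can compute a drawing of $G$ with at most $\net(\pi)$ crossings.
\end{lemma}
\begin{proof}
Place each vertex of $H$ on its layer, using its rank in $\pi$ as horizontal coordinate. Give the leaves distinct coordinates, each differing by less than $1/2$ from that of its neighbor.

Two crossing edges have no common endpoint, and their horizontal ranges overlap. Hence two edges that are incident to leaves do not cross. If the edge from a leaf to its neighbor $z$ crosses an edge $e$ of $H$, then $e$ passes $z$. If two edges of $H$ cross, then one of them passes an endpoint of the other. So every crossing consists of an edge of $H$ that passes some $z\in V(H)$ and an edge of $G$ incident to $z$. There are at most $\sum_z\deg(z)\pass_\pi(z)=\net(\pi)$ such pairs.
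\end{proof}

For the converse, we compare vertices of different layers by a majority vote, in the spirit of the median heuristic~\cite{EW} and of the arrangement used by Shahrokhi et al.~\cite{SSSV}. Here the result need not be transitive.

\begin{lemma}
\label{lem:totournament}
From a relaxed drawing $(T_X,T_Y)$ of $G$ with $c$ crossings, we can compute a tournament $T$ on $V(H)$ with $\net(T)\le 10c$.
\end{lemma}
\begin{proof}
For $x\in X$ and $y\in Y$, let $L(y,x)$ and $R(y,x)$ be the numbers of neighbors of $y$ in $G$ that lie in $N^-_{T_X}(x)$ and in $N^+_{T_X}(x)$, respectively. Let $\mu(y,x)$ be the smaller of these two numbers. We extend $T_X$ and $T_Y$ by the arc $y\to x$ if $L(y,x)\ge R(y,x)$, and by $x\to y$ otherwise. Let $T$ be the restriction of the resulting tournament to $V(H)$. We use twice that there are $2c$ ordered pairs of crossing edges.

First, let $x\in X\cap V(H)$. By the choice of the arc between $x$ and $y$, at most $\mu(y,x)$ edges incident to $y$ pass $x$. Hence $\pass_T(x)\le\sum_{y\in Y}\mu(y,x)$. For each $y$, there are at least $\deg(x)-1\ge\deg(x)/2$ edges $(x,y')$ with $y'\ne y$. Such an edge crosses $R(y,x)$ edges incident to $y$ if $y\to y'$, and $L(y,x)$ of them otherwise. So at least $\deg(x)\pass_T(x)/2$ ordered crossing pairs have their first edge incident to $x$. This gives
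\[
 \sum_{x\in X\cap V(H)}\deg(x)\pass_T(x)\le 4c.
\]

Second, suppose that an edge $(x,y)$ passes $y'\in Y\cap V(H)$. If $y\to y'\to x$, then $L(y',x)\ge R(y',x)$, and $(x,y)$ crosses $L(y',x)$ edges incident to $y'$. If $x\to y'\to y$, then the same holds with $L$ and $R$ exchanged. Since $G$ is simple, $L(y',x)+R(y',x)\ge\deg(y')-1$. Thus, in both cases, $(x,y)$ crosses at least $\lfloor\deg(y')/2\rfloor\ge\deg(y')/3$ edges incident to $y'$. This gives
\[
 \sum_{y'\in Y\cap V(H)}\deg(y')\pass_T(y')\le 6c.
\]
Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of \cref{thm:two}]
Apply \cref{lem:totournament}, then \cref{lem:round}, and then \cref{lem:todrawing}. The second claim follows with \cref{obs:relax}.
\end{proof}

\section{Stability of QuickSort}
\label{sec:stable}

In this section, all tournaments and their subtournaments are sorted with the same random times. We prove the following theorem, without trying to optimize the constant.

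\begin{theorem}
\label{thm:stable}
Any two tournaments $A$ and $B$ on the same vertex set satisfy
\[
 \Ex\,K\big(\qs(A),\qs(B)\big)\le 1609\,K(A,B).
\]
\end{theorem}

We denote the left-hand side by $d(A,B)$. Since $d$ satisfies the triangle inequality, it suffices to study the reversal of a single arc. The reversal matters only if one endpoint becomes a pivot while the other one is in the same subproblem. The other endpoint then changes sides, and since it may later be a pivot itself, it can disturb the order on both sides. To measure this effect, we define, for a tournament $T$ on $V$ and a vertex $z$,
\[
 \del(T,z)=\Ex\,K\big(\qs(T)-z,\ \qs(T-z)\big),\qquad
 \front(T,z)=\Ex\,K\big(\qs(T),\ z\cdot\qs(T-z)\big).
\]
By \cref{eq:position}, we have
\begin{equation}
\label{eq:front}
 \front(T,z)=|N^-_T(z)|+\del(T,z).
\end{equation}
Our main task is to show that $\front(T,z)=O(|N_T^-(z)|)$, however large $T$ is.

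We follow the subproblem that contains $z$ as if $z$ never became a pivot. Formally, the \emph{cell} of $z$ is a set $C(s)\subseteq V\setminus\{z\}$ that changes with the time $s\ge0$. Initially, $C(0)=V\setminus\{z\}$. If a vertex $p$ is still in the cell just before time $t(p)$, then $p$ \emph{fires} at time $t(p)$. The cell is then intersected with $N_T^+(p)$ if $p\to z$, and with $N_T^-(p)$ otherwise. We write $C(s^-)$ for the cell just before time $s$, and we set $M(s)=|C(s)|$.

The cell does not depend on $t(z)$. As the exponential distribution is memoryless, the cell is a finite Markov chain in which each current member fires at rate~$1$. Given the history up to a stopping time $s$, the remaining waiting times of the vertices in $C(s)$ are independent and exponential. From then on, the process behaves like the cell of $z$ in $T[C(s)+z]$.

For a set $Z\subseteq V\setminus\{z\}$, let $r(s)=|C(s)\cap Z|$, and let $\kappa$ be the first time at which a vertex of $Z$ fires ($\kappa=\infty$ if none does). Vertices of $Z$ fire at total rate $r(s)$. Hence every nonnegative measurable function $\varphi$ satisfies
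\begin{equation}
\label{eq:rate}
 \Ex\big[\one_{\kappa<\infty}\,\varphi(\kappa,C(\kappa^-))\big]=\Ex\int_0^\kappa\varphi(s,C(s))\,r(s)\,ds.
\end{equation}
For $\varphi=1$, this yields
\begin{equation}
\label{eq:one}
 \Ex\int_0^\kappa r(s)\,ds\le 1.
\end{equation}
In the following four lemmas, $Z=N_T^-(z)$.

\begin{lemma}
\label{lem:shrink}
We have $\Ex\int_0^\infty M(s)^2\,ds\le 4M(0)$, and $\Ex\,M(s)\le 4/s$ for every $s>0$.
\end{lemma}
\begin{proof}
Suppose that the cell consists of $i$ in-neighbors and $j$ out-neighbors of $z$. If an in-neighbor of $z$ fires, it removes itself and its own in-neighbors from the cell. If an out-neighbor of $z$ fires, it removes itself and its own out-neighbors. Counting only the removals within the two groups, we see that the cell loses vertices at an expected rate of at least $\binom{i+1}{2}+\binom{j+1}{2}\ge(i+j)^2/4$. So $m(s)=\Ex\,M(s)$ satisfies
\[
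 m'(s)\le-\Ex[M(s)^2]/4\le-m(s)^2/4.
\]
Integrating the first inequality gives the first claim. The second gives $(1/m)'\ge1/4$ wherever $m>0$, which implies the second claim.
\end{proof}

For $C\subseteq V\setminus\{z\}$, let $g(C)=d\big(T[C],\ T[C\cap Z]\cdot T[C\setminus Z]\big)$. This is the effect of using $z$ as a pivot when its cell is $C$.

\begin{lemma}
\label{lem:crude}
We have $\del(T,z)=\Ex\,g(C(t(z)))$ and
\[
 \front(T,z)\le r(0)+5\,\Ex\int_0^\infty r(s)M(s)\,ds.
\]
\end{lemma}
\begin{proof}
Perform the pivots in $T$ and in $T-z$ side by side. By induction over the pivots, at every time $s<t(z)$ the two current tournaments have the form
\begin{equation}
\label{eq:form}
 P\cdot T[C(s)+z]\cdot P'\qquad\text{and}\qquad P\cdot T[C(s)]\cdot P'
\end{equation}
with the same tournaments $P$ and $P'$. Let $C=C(t(z))$. The pivot at $z$ replaces the middle part of the first tournament by $T[C\cap Z]\cdot z\cdot T[C\setminus Z]$. So the two outputs, without $z$, differ only within $C$. Since the remaining waiting times in $C$ are independent and exponential, their conditional expected distance is $g(C)$. This proves the identity. As $t(z)$ is independent of the cell and has density at most $1$, we get
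\begin{equation}
\label{eq:del}
 \del(T,z)\le\Ex\int_0^\infty g(C(s))\,ds.
\end{equation}

We use \cref{eq:del} twice. First, the trivial bound $g(C)\le|C|^2/2$ and \cref{lem:shrink} yield $\del(T,z)\le2|V|$, for every tournament and every vertex. Hence any two tournaments $A$ and $B$ on a set $U$ that differ only in arcs at one vertex $u$ satisfy
\[
 d(A,B)\le|U|+\del(A,u)+\del(B,u)\le5|U|.
\]
Second, we can turn $T[C]$ into $T[C\cap Z]\cdot T[C\setminus Z]$ by changing the arcs at one vertex of $C\cap Z$ at a time. Thus $g(C)\le5\,|C\cap Z|\,|C|$. Now \cref{eq:front,eq:del} give the claimed inequality.
\end{proof}

The bound in \cref{lem:crude} can exceed the in-degree of $z$ by a logarithmic factor. The next lemma shows that this loss disappears when we integrate over the time before $\kappa$.

\begin{lemma}
\label{lem:integral}
We have $\Ex\int_0^\kappa\front(T[C(s)+z],z)\,ds\le401$.
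\end{lemma}
\begin{proof}
We apply \cref{lem:crude} to $T[C(s)+z]$. By the Markov property and \cref{eq:one}, the left-hand side is at most
\[
 1+5\,\Ex\int_0^\kappa\!\int_s^\infty r(s')M(s')\,ds'\,ds=1+5(J_1+J_2),
\]
where, after exchanging the order of integration,
\[
 J_1=\Ex\int_0^\kappa s\,r(s)M(s)\,ds,\qquad
 J_2=\Ex\Big[\one_{\kappa<\infty}\,\kappa\int_\kappa^\infty r(s)M(s)\,ds\Big].
\]
The function $s\mapsto\one_{\kappa>s}\,r(s)$ is nonincreasing. Given the history up to time $s/2$, the expectation of $M(s)$ is at most $8/s$ by \cref{lem:shrink}. With \cref{eq:one}, we obtain
\[
 J_1\le\int_0^\infty s\,\Ex\big[\one_{\kappa>s/2}\,r(s/2)\,M(s)\big]\,ds
 \le8\int_0^\infty\Ex\big[\one_{\kappa>s/2}\,r(s/2)\big]\,ds\le16.
\]
To bound $J_2$, we use $r\le M$ and apply \cref{lem:shrink} from time $\kappa$ on. Since $M(\kappa)\le|C(\kappa^-)|$, \cref{eq:rate} with $\varphi(s,C)=s|C|$ gives
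\[
 J_2\le4\,\Ex\big[\one_{\kappa<\infty}\,\kappa\,|C(\kappa^-)|\big]=4J_1\le64.
\]
The total is at most $1+5\cdot80=401$.
\end{proof}

\begin{lemma}
\label{lem:front}
We have $\front(T,z)\le804\,|N_T^-(z)|$.
\end{lemma}
\begin{proof}
Let $Z=\{u_1,\dots,u_\delta\}$. By \cref{eq:front}, it suffices to show that $\del(T,z)\le803\,\delta$. We use induction on $|V|$; the case $|V|=1$ is trivial. We split the expectation $\del(T,z)=\Ex\,g(C(t(z)))$ into two parts and show that each is at most $803\,\delta/2$.

\proofsubparagraph*{An in-neighbor comes first.}
Suppose that $\kappa<t(z)$. Given the history up to time $\kappa$, the expectation of $g(C(t(z)))$ is $\del(T[C(\kappa)+z],z)$. By induction, this is at most $803\,r(\kappa)$. Given $C(\kappa^-)$, the vertex that fires at time $\kappa$ is uniformly distributed in $C(\kappa^-)\cap Z$, and only its out-neighbors stay in the cell. The average out-degree of a tournament with at most $\delta$ vertices is at most $\delta/2$. So this part contributes at most $803\,\Ex[\one_{\kappa<\infty}\,r(\kappa)]\le803\,\delta/2$.

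\proofsubparagraph*{The vertex $z$ comes first.}
As in \cref{eq:del}, the event $t(z)<\kappa$ contributes at most $\Ex\int_0^\kappa g(C(s))\,ds$. Let $Z_i=\{u_1,\dots,u_{i-1}\}$. We claim that every set $C\subseteq V\setminus\{z\}$ satisfies
\begin{equation}
\label{eq:telescope}
 g(C)\le\binom{|C\cap Z|}{2}+\sum_{i\colon u_i\in C}\front(T[C\setminus Z_i],u_i).
\end{equation}
To see this, start with $\qs(T[C])$. For each $u_i\in C$, in order of increasing $i$, replace the suffix $\qs(T[C\setminus Z_i])$ by $u_i\cdot\qs(T[C\setminus Z_i]-u_i)$. The expected distances of these steps are the terms of the sum. We end with some order of $C\cap Z$, followed by $\qs(T[C\setminus Z])$. Changing the first part to $\qs(T[C\cap Z])$ accounts for the binomial coefficient.

By \cref{eq:one}, the binomial coefficient contributes at most $\frac\delta2\,\Ex\int_0^\kappa r(s)\,ds\le\delta/2$. For the $i$-th term of the sum, let $C_i(s)$ be the cell of $u_i$ in the tournament $T[V\setminus(Z_i+z)]$. Let $\kappa_i$ be the first time at which an in-neighbor of $u_i$ fires in this cell. We claim that
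\begin{equation}
\label{eq:couple}
 s<\kappa\ \text{ and }\ u_i\in C(s)\quad\Longrightarrow\quad s<\kappa_i\ \text{ and }\ C(s)\setminus Z_i=C_i(s)+u_i.
\end{equation}
Assume the left-hand side. The two sets are equal at time $0$. Suppose that they are equal just before a time $t(p)\le s$. If $p$ is not in the cell of $z$, then it is not in the cell of $u_i$ either, and nothing changes. Otherwise $p\notin Z$, because $t(p)<\kappa$. So $p$ fires in both cells, and the cell of $z$ is intersected with $N_T^-(p)$. Since $u_i$ stays in this cell, we have $u_i\to p$. Hence the cell of $u_i$ is also intersected with $N_T^-(p)$, and $p$ is not an in-neighbor of $u_i$. This proves \cref{eq:couple}.

By \cref{eq:couple}, the $i$-th term of \cref{eq:telescope} contributes at most
\[
 \Ex\int_0^{\kappa_i}\front(T[C_i(s)+u_i],u_i)\,ds,
\]
which is at most $401$ by \cref{lem:integral}. In total, this part contributes at most $\delta/2+401\,\delta=803\,\delta/2$.
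\end{proof}

Reversing all arcs of $T$ reverses $\qs(T)$. So \cref{lem:front} also shows that the expected distance between $\qs(T)$ and $\qs(T-z)\cdot z$ is at most $804\,|N_T^+(z)|$.

\begin{proof}[Proof of \cref{thm:stable}]
By the triangle inequality, we may assume that $A$ and $B$ differ only in that $a\to b$ in $A$ and $b\to a$ in $B$. For a set $U$ that does not contain both $a$ and $b$, we write $\qs(U)$ for $\qs(A[U])=\qs(B[U])$. Let $C(s)$ be the cell of $a$ in $A-b$. It is independent of $t(a)$ and $t(b)$. We now define $r$ and $\kappa$ with respect to the set $Z$ of all vertices $z\notin\{a,b\}$ with $a\to z\to b$ or $b\to z\to a$.

Perform the pivots in $A$ and in $B$ side by side. As in \cref{eq:form}, at every time $s<\min\{\kappa,t(a),t(b)\}$, the current tournaments are $P\cdot A[C(s)+a+b]\cdot P'$ and $P\cdot B[C(s)+a+b]\cdot P'$ for some $P$ and $P'$. If the minimum is $\kappa$, then the pivot at time $\kappa$ puts $a$ and $b$ into different parts, and the two tournaments become equal.

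Suppose that the minimum is $t(a)$. Let $L$ and $R$ be the sets of in-neighbors and out-neighbors of $a$ in $C(t(a))$, respectively. Then $\qs(A)$ and $\qs(B)$ agree except for one interval, where they read
\[
 \qs(L)\cdot a\cdot\qs(R+b)\qquad\text{and}\qquad\qs(L+b)\cdot a\cdot\qs(R).
\]
We go from the first order to the second via $\qs(L)\cdot a\cdot b\cdot\qs(R)$ and $\qs(L)\cdot b\cdot a\cdot\qs(R)$. By \cref{lem:front} and its reversed version, the conditional expected distance is at most
\[
 804\,|R\cap N_A^-(b)|+1+804\,|L\cap N_A^+(b)|=1+804\,r(t(a)).
\]
If the minimum is $t(b)$, we get $1+804\,r(t(b))$ by symmetry. Both $t(a)$ and $t(b)$ have density at most $1$, so \cref{eq:one} yields
\[
 d(A,B)\le1+2\cdot804\;\Ex\int_0^\kappa r(s)\,ds\le1609.\qedhere
\]
\end{proof}

\section{Algorithm for Many Layers}
\label{sec:many}

We call an $h$-layer network \emph{balanced} if, for $1<i<h$, every vertex of $V_i$ has as many edges to $V_{i-1}$ as to $V_{i+1}$. The number $h$ is part of the input.

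\defproblem{\BCM}{A balanced layered network $G$, with precedence and block constraints on each layer.}{Among the drawings of $G$ that satisfy all constraints, find one with the minimum number of crossings, or report that there is none.}

Every 2-layer network is balanced. So the problem contains \TSCM with edge weights, where a crossing costs the product of the two weights. With the leaf sets of subtrees as blocks, it contains the tanglegram problem~\cite{Buchin} for trees of arbitrary degree. A storyline~\cite{KNPSS,GJLM} in which all characters are present at all times is a balanced network with one layer per time step, one path per character, and one block per meeting. A layered Sankey diagram with integer flows is balanced if the flow is conserved at its inner vertices.

\begin{theorem}
\label{thm:many}
Given a relaxed drawing of a balanced network with $c$ crossings, we can compute in polynomial time a random drawing with at most $1609c$ crossings in expectation. It satisfies every precedence and block constraint that the relaxed drawing satisfies. Consequently, \BCM admits an $O(\sqrt{\log n})$-approximation.
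\end{theorem}

Let $(T_1,\dots,T_h)$ be the relaxed drawing. The drawing is computed as follows.
\begin{enumerate}
\item At each inner vertex, match the edges to the previous layer arbitrarily with the edges to the next layer. This partitions the edges into paths from $V_1$ to $V_h$, which we call \emph{strands}.
\item Give the strands distinct times, in uniformly random order. The time of a vertex is the earliest time of a strand through it. Isolated vertices get distinct times after all others.
\item Return $(\qs(T_1),\dots,\qs(T_h))$.
\end{enumerate}
Each strand $\sigma$ contains exactly one vertex $\sigma_i$ of $V_i$, so the times within a layer are distinct. A tournament $A$ on the strands \emph{refines} a tournament $T$ on $V_i$ if $\sigma_i\to\tau_i$ in $T$ implies $\sigma\to\tau$ in $A$, for all strands $\sigma$ and $\tau$.

\begin{lemma}
\label{lem:refine}
If $A$ refines a tournament $T$ on $V_i$, then $\qs(A)$ refines $\qs(T)$.
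\end{lemma}
\begin{proof}
We first show that $A^\rho$ refines $T^{\rho_i}$ for every strand $\rho$. Let $\sigma$ and $\tau$ be strands with $\sigma_i\ne\tau_i$. If $\rho_i\in\{\sigma_i,\tau_i\}$, then $\rho,\sigma,\tau$ do not form a directed triangle. So neither the arc between $\sigma$ and $\tau$ nor that between $\sigma_i$ and $\tau_i$ is reversed. Otherwise, $\rho,\sigma,\tau$ form a directed triangle if and only if $\rho_i,\sigma_i,\tau_i$ do. So either both arcs are reversed or none is.

We apply this to all strands in order of increasing time. Repeated pivots at a vertex have no effect, so $T$ is pivoted at its non-isolated vertices in the order of their times. The later pivots at isolated vertices do not change the arcs between non-isolated vertices.
\end{proof}

\begin{proof}[Proof of \cref{thm:many}]
The constraints are preserved by \cref{lem:pivot}. Fix $i<h$, and let $c_i$ be the number of crossings between $V_i$ and $V_{i+1}$ in the relaxed drawing. We define two tournaments $A$ and $B$ on the strands. For distinct strands $\sigma$ and $\tau$, there are three cases.
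\begin{itemize}
\item If $\sigma_i\ne\tau_i$ and $\sigma_{i+1}\ne\tau_{i+1}$, then $A$ follows $T_i$ and $B$ follows $T_{i+1}$.
\item If the strands differ in exactly one of the two layers, then both $A$ and $B$ follow the tournament on that layer.
\item If the strands agree in both layers, then $A$ and $B$ use the same arbitrary direction.
\end{itemize}
Then $A$ refines $T_i$, $B$ refines $T_{i+1}$, and $K(A,B)=c_i$. Neither $A$ nor $B$ depends on the times. By \cref{lem:refine}, if two strands cross between $V_i$ and $V_{i+1}$ in the output, then $\qs(A)$ and $\qs(B)$ order them differently. As $\qs$ depends only on the order of the times, \cref{thm:stable} bounds the expected number of such pairs by $1609\,c_i$. Summing over $i$ proves the first claim.

By \cref{lem:pivot}, the constraints can be satisfied by a drawing if and only if they can be satisfied by a relaxed drawing. The latter is an instance of \textsc{2-SAT}. If it is satisfiable, we apply \cref{obs:relax}, run the algorithm above $O(\log n)$ times, and return the best drawing. By Markov's inequality, we lose only a constant factor with high probability.
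\end{proof}

\section{Hardness and Lower Bound Example}
\label{sec:lower}

Garey and Johnson~\cite{GJ} derived the NP-hardness of crossing minimization from that of linear arrangement. A different reduction between these problems nearly preserves the ratio.

\begin{proposition}[$\star$]
\label{prop:hard}
An $\alpha(n)$-approximation for \TSCM, with $\alpha$ nondecreasing, yields an $(\alpha(n^{O(1)})+1)$-approximation for \MLA.
\end{proposition}

Thus any asymptotic improvement of the ratio in \cref{thm:two} also improves \cref{thm:mla}. Under the Small-Set Expansion Hypothesis, \MLA is NP-hard to approximate within any constant factor~\cite{RST}, so the same holds for \TSCM. For \BCM, this already follows from the Unique Games Conjecture, by the result of Buchin et al.~\cite{Buchin} on binary tanglegrams.

Next, we show that the first claim of \cref{thm:many} needs the balance condition.

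\begin{proposition}
\label{prop:gap}
For every $W\ge1$, there is a 3-layer network with precedence constraints that has a feasible relaxed drawing with one crossing, whereas every feasible drawing has at least $W$ crossings.
\end{proposition}
\begin{proof}
The outer layers are ordered as $a_1\prec a_2\prec a_3$ and $b_1\prec b_2\prec b_3$. The middle layer is $\{u,u',v,v'\}$. The network consists of $W$ parallel edges $a_2u$, of $W$ parallel edges $u'b_2$, and of the two paths $a_1vb_3$ and $a_3v'b_1$. A drawing with fewer than $W$ crossings needs both $v\to u\to v'$ and $v'\to u'\to v$, which is impossible in a linear order. In any tournament that contains these four arcs, only the two paths cross, and they cross once.
\end{proof}

\section{Open Problems}

Our results do not cover unbalanced networks with three or more layers, and \cref{prop:gap} shows that, at least in the presence of constraints, they require a stronger relaxation. Do they admit a polylogarithmic approximation? Our rounding controls sums, but not maxima. Can it be adapted to the two-sided version of the local problem studied in~\cite{OSLCM}, or to cutwidth? Finally, what are the best constants in \cref{thm:two,thm:stable}?

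\begin{thebibliography}{99}

\bibitem{ACMM}
A.~Agarwal, M.~Charikar, K.~Makarychev, and Y.~Makarychev.
$O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems.
In {\em Proc. STOC}, pages 573--581, 2005.

\bibitem{ACN}
N.~Ailon, M.~Charikar, and A.~Newman.
Aggregating inconsistent information: Ranking and clustering.
{\em J. ACM}, 55(5), 2008.

\bibitem{AM}
N.~Ailon and M.~Mohri.
An efficient reduction of ranking to classification.
In {\em Proc. COLT}, 2008. arXiv:0710.2889.

\bibitem{ARV}
S.~Arora, S.~Rao, and U.~Vazirani.
Expander flows, geometric embeddings and graph partitioning.
{\em J. ACM}, 56(2), 2009.

\bibitem{BHTW}
S.~B\"ocker, F.~H\"uffner, A.~Truss, and M.~Wahlstr\"om.
A faster fixed-parameter approach to drawing binary tanglegrams.
In {\em Proc. IWPEC}, 2009.

\bibitem{Bonnet}
\'E.~Bonnet.
Constant-factor hardness of treewidth and related parameters, 2026. arXiv:2612.04558.

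\bibitem{BRS}
G.~Br\"uckner, I.~Rutter, and P.~Stumpf.
Level planarity: Transitivity vs.\ even crossings.
In {\em Proc. GD}, 2018.

\bibitem{BWZ}
C.~Buchheim, A.~Wiegele, and L.~Zheng.
Exact algorithms for the quadratic linear ordering problem.
{\em INFORMS J. Comput.}, 22(1):168--177, 2010.

\bibitem{Buchin}
K.~Buchin, M.~Buchin, J.~Byrka, M.~N\"ollenburg, Y.~Okamoto, R.~I. Silveira, and A.~Wolff.
Drawing (complete) binary tanglegrams: Hardness, approximation, fixed-parameter tractability.
{\em Algorithmica}, 62:309--332, 2012.

\bibitem{CHK}
K.~Censor-Hillel, E.~Haramaty, and Z.~Karnin.
Optimal dynamic distributed MIS.
In {\em Proc. PODC}, 2016.

\bibitem{CHKR}
M.~Charikar, M.~T. Hajiaghayi, H.~Karloff, and S.~Rao.
$\ell_2^2$ spreading metrics for vertex ordering problems.
{\em Algorithmica}, 56(4):577--604, 2010. Conference version in SODA 2006.

\bibitem{EW}
P.~Eades and N.~C. Wormald.
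Edge crossings in drawings of bipartite graphs.
{\em Algorithmica}, 11(4):379--403, 1994.

\bibitem{ENRS}
G.~Even, J.~Naor, S.~Rao, and B.~Schieber.
Divide-and-conquer approximation algorithms via spreading metrics.
{\em J. ACM}, 47(4):585--616, 2000.

\bibitem{FL}
U.~Feige and J.~R. Lee.
An improved approximation ratio for the minimum linear arrangement problem.
{\em Inf. Process. Lett.}, 101(1):26--29, 2007.

\bibitem{FGISZ}
F.~V. Fomin, P.~A. Golovach, T.~Inamdar, S.~Saurabh, and M.~Zehavi.
Tight parameterized (in)tractability of layered crossing minimization: Subexponential algorithms and kernelization, 2025. arXiv:2510.13335.

\bibitem{GJ}
M.~R. Garey and D.~S. Johnson.
Crossing number is NP-complete.
{\em SIAM J. Algebraic Discrete Methods}, 4(3):312--316, 1983.

\bibitem{OSLCM}
P.~Giannopoulos, M.~Goetze, G.~Gutowski, M.~L\"offler, M.~N\"ollenburg, Y.~Okada, J.~Rollin, B.~Vogtenhuber, and A.~Wolff.
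One-sided local crossing minimization, 2025. arXiv:2510.00331.

\bibitem{GJLM}
M.~Gronemann, M.~J\"unger, F.~Liers, and F.~Mambelli.
Crossing minimization in storyline visualization.
In {\em Proc. GD}, 2016. arXiv:1608.08027.

\bibitem{ITT}
S.~Iwata, P.~Tetali, and P.~Tripathi.
Approximating minimum linear ordering problems.
In {\em Proc. APPROX}, 2012.

\bibitem{KNPSS}
I.~Kostitsyna, M.~N\"ollenburg, V.~Polishchuk, A.~Schulz, and D.~Strash.
On minimizing crossings in storyline visualizations.
In {\em Proc. GD}, 2015. arXiv:1509.00442.

\bibitem{Nag}
H.~Nagamochi.
An improved bound on the one-sided minimum crossing number in two-layered drawings.
{\em Discrete Comput. Geom.}, 33(4):569--591, 2005.

\bibitem{RST}
P.~Raghavendra, D.~Steurer, and M.~Tulsiani.
Reductions between expansion problems.
In {\em Proc. CCC}, 2012. arXiv:1011.2586.

\bibitem{Rand}
B.~Randerath, E.~Speckenmeyer, E.~Boros, P.~Hammer, A.~Kogan, K.~Makino, B.~Simeone, and O.~\v{C}epek.
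A satisfiability formulation of problems on level graphs.
{\em Electron. Notes Discrete Math.}, 9:269--277, 2001.

\bibitem{RR}
S.~Rao and A.~W. Richa.
New approximation techniques for some linear ordering problems.
{\em SIAM J. Comput.}, 34(2):388--404, 2004.

\bibitem{RAK}
R.~Ravi, A.~Agrawal, and P.~Klein.
Ordering problems approximated: Single-processor scheduling and interval graph completion.
In {\em Proc. ICALP}, 1991.

\bibitem{SSSV}
F.~Shahrokhi, O.~S\'ykora, L.~A. Sz\'ekely, and I.~Vrt'o.
On bipartite drawings and the linear arrangement problem.
{\em SIAM J. Comput.}, 30(6):1773--1789, 2001.

\bibitem{STT}
K.~Sugiyama, S.~Tagawa, and M.~Toda.
Methods for visual understanding of hierarchical system structures.
{\em IEEE Trans. Syst. Man Cybern.}, 11(2):109--125, 1981.

\bibitem{vZW}
A.~van Zuylen and D.~P. Williamson.
Deterministic pivoting algorithms for constrained ranking and clustering problems.
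{\em Math. Oper. Res.}, 34(3):594--620, 2009.

\end{thebibliography}

\appendix

\section{Omitted Proof from \cref{sec:mla}}

\begin{proof}[Proof of \cref{cor:others}]
In \textsc{Minimum Storage-Time Product}~\cite{RAK}, we are given an acyclic directed multigraph whose vertices are tasks with durations $w$. Each arc $(a,b)$ is a unit of data that must be stored from task $a$ until task $b$. We seek a topological order that minimizes the total storage time. This cost is $\net(\pi)$, plus a nonnegative constant if the durations of $a$ or $b$ themselves are counted. We proceed as in the proof of \cref{thm:mla}, with the hard constraint $a\prec b$ for every arc $(a,b)$. By \cref{lem:pivot}, the pivots of \cref{lem:round} preserve these constraints.

In \textsc{Minimum Containing Interval Graph}~\cite{RAK}, we seek an interval supergraph of a graph $H=(V,E)$ with the minimum total number of edges. Let $N[v]$ be the closed neighborhood of $v$ in $H$, and let $f(U)$ be the number of vertices in $U$ that have a neighbor outside $U$. Then $f(U)=|U|-\sum_{v\in V}\one_{N[v]\subseteq U}$. Each function $U\mapsto-\one_{N[v]\subseteq U}$ is submodular, and hence so is $f$.

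We recall why the optimum equals $\min_\pi\Phi_f(\pi)$. Given a linear order $\pi$, represent $v$ by the interval from its own position to the last position of a vertex in $N[v]$. This defines an interval supergraph of $H$. In it, $v$ is adjacent to a later vertex $z$ if and only if $v$ is counted in $f(N_\pi^-(z))$. So it has $\Phi_f(\pi)$ edges. Conversely, take any interval supergraph, and let $\pi$ sort its intervals by their left endpoints. If $v$ is counted in $f(N^-_\pi(z))$, then the interval of $v$ contains the left endpoint of the interval of $z$. So there are at least $\Phi_f(\pi)$ edges.

By \cref{prop:submodular}, it remains to approximate $\Phi_f$ over all tournaments. For distinct vertices $v$ and $z$, introduce a variable $y_{v,z}$. Add the hard clause $[u\to z]\lor y_{v,z}$ for each neighbor $u\ne z$ of $v$, and the hard clause $y_{v,z}$ if $z$ is a neighbor of $v$. Finally, add the ordinary clause $[z\to v]\lor\neg y_{v,z}$. For a fixed tournament $T$, the hard clauses force $y_{v,z}$ to be true exactly if $v$ has a neighbor outside $N_T^-(z)$. So the minimum number of violated clauses over all feasible choices of the new variables is $\Phi_f(T)$, and \cref{thm:acmm} applies.
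\end{proof}

\section{Omitted Proof from \cref{sec:lower}}

\begin{proof}[Proof of \cref{prop:hard}]
Let $H$ be a multigraph with $m\ge1$ edges and unit vertex weights, and let $W=2m^2$. We construct a simple 2-layer network with $X=V(H)$. For each vertex of $H$, the layer $Y$ contains $W$ leaves adjacent to it. For each edge $ab$ of $H$, it contains a vertex $y_{ab}$ adjacent to $a$ and $b$.

Fix a linear order $\pi$ of $X$. If $ab$ passes $z$, then each of the $W$ leaf edges at $z$ crosses one of the two edges at $y_{ab}$, for every order of $Y$. So every drawing that uses $\pi$ has at least $W\net(\pi)$ crossings. Conversely, order the leaves like their neighbors, and put each $y_{ab}$ into the gap that follows the leaves of the earlier one of $a$ and $b$. Then the leaf edges are involved in exactly $W\net(\pi)$ crossings. The other $2m$ edges cross each other fewer than $W$ times.

Let $\nu$ be the minimum net cost of a linear order of $V(H)$. By the above, an $\alpha$-approximate drawing uses an order $\pi$ with $\net(\pi)\le\alpha(\nu+1)$. The total edge length of $\pi$ is therefore at most $m+\alpha(\nu+1)\le(\alpha+1)(m+\nu)$, and $m+\nu$ is the optimum.
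\end{proof}

\end{document}
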